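# Infinitely many solutions of the Brezis–Nirenberg problem in dimensions four, five and six, with and without jumping nonlinearities

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge4$, be a smooth bounded domain with first Dirichlet eigenvalue $\lambda_1$. Let $p=2N/(N-2)$ and $a,b>0$. We study
$$-\Delta u=bu^+-au^-+|u|^{p-2}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{P}$$
For $a=b=\lambda$ this is the Brezis–Nirenberg problem (BN), which has a positive solution for $0<\lambda<\lambda_1$ [BN].

**Known results.** For $N\ge7$ and every $\lambda>0$, Devillanova and Solimini [DS] proved that (BN) has infinitely many solutions, and Schechter and Zou [SZ] obtained infinitely many sign-changing ones. The compactness theorem behind these results fails for $N\le6$.

For $N=4,5,6$, infinitely many solutions were known only on symmetric domains [FJ]. On general domains, Clapp and Weth [CW] obtained $(N+1)/2$ pairs when $\lambda$ is not an eigenvalue, and $(N+2)/2$ pairs when $\lambda<\lambda_1$. Eigenvalues are treated in [CW, CSZ]. For $N=4$, the existence of even one solution at every eigenvalue was proved only in 2026 [HLWW]. The existence of infinitely many sign-changing solutions on general domains for $N\le6$ is posed in [LVWW, Open questions 2 and 4].

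For $a\ne b$ the equation is not odd. Let $\Sigma$ be the Dancer–Fučík spectrum, the closed set of $(a,b)$ for which $-\Delta u=bu^+-au^-$ has a nonzero solution in $H^1_0(\Omega)$. Perera and Sportelli [PS] found one nontrivial solution of (P) when $(a,b)$ lies in a square $(\lambda_{l-1},\lambda_{l+1})^2$, either below the minimal curve of $\Sigma$ ($N\ge4$), or on or above the maximal curve ($N\ge5$).

**New results.** We make no symmetry, convexity or genericity assumption on $\Omega$.

**Theorem A.** *Problem (BN) has a sequence of sign-changing solutions with energies tending to infinity*

1. *for $N\in\{4,5\}$ and every $\lambda>\lambda_1$, eigenvalues included;*
2. *for $N\in\{4,5,6\}$ and almost every $\lambda>0$.*

This is the case $a=b$ of the next two theorems. In them $E$ is the energy and $c_*$ is the energy of one Aubin–Talenti bubble.

**Theorem B.** *Let $N\in\{4,5\}$ and $\max(a,b)>\lambda_1$. For every large integer $k$, (P) has a sign-changing solution with $E(u_k)=kc_*+o(1)$.*

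No condition involving $\Sigma$ is needed. The case $\min(a,b)<\lambda_1$ is covered by [BN], and $a=b=\lambda_1$ by [CW]. Hence *for $N=4,5$, (P) has a nontrivial solution for all $a,b>0$.*

Let $\mathcal R$ be the union of the components of $(0,\infty)^2\setminus\Sigma$ that meet the diagonal. It contains the open regions treated in [PS].

**Theorem C.**

1. *Let $N\ge4$. On each line parallel to the diagonal, for almost every $(a,b)\in\mathcal R$, (P) has sign-changing solutions $u_n$ with $E(u_n)\to\infty$ and $u_n\to0$ in $L^2$.*
2. *Let $N\ge7$. For every $(a,b)\in\mathcal R$ and every large $k=2^j$, (P) has a sign-changing solution with $E(u_k)=kc_*+o(1/k)$.*

We do not remove the exceptional null set in Theorem A when $N=6$ or $\lambda\le\lambda_1$, and we do not treat $N=3$.

**Methods.** Theorem B (§2) places $k$ positive bubbles in a small negative background. Their limiting density solves an obstacle problem, related to the eigenvalue optimization in [Eg]. The use of $k$ as the parameter goes back to Wei and Yan [WY]; see also [SWY]. Maximizing over configurations by moving one bump at a time is in the spirit of [CPS]. A bubble on a background of opposite sign, for $\lambda\to\lambda_1$, appears in [IV].

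Theorem C (§§3–4) rests on a new linking. Collinear chains of alternating bubbles link, modulo 2, with a cycle of the kind used in Gromov's waist theorem [Gr]. We combine this with Struwe's monotonicity trick [St] and, as in [DS], with a local Pohozaev identity.

**Notation.** Put $\alpha=N-2$, $f(u)=|u|^{p-2}u$ and $g(u)=bu^+-au^-$. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the Dirichlet product and norm on $D^{1,2}(\mathbb R^N)\supset H:=H^1_0(\Omega)$, and let $|\cdot|_r$ be the $L^r$ norm. Set
$$I(u)=\|u\|^2-\int g(u)u,\qquad E(u)=\tfrac12I(u)-\tfrac1p|u|_p^p .$$
Write $\phi_{x,\varepsilon}=\varepsilon^{-\alpha/2}\phi((\cdot-x)/\varepsilon)$. The bubble $U=(N\alpha)^{\alpha/4}(1+|x|^2)^{-\alpha/2}$ solves $-\Delta U=f(U)$, and $c_*=\|U\|^2/N$. Constants $c,C$ never depend on $k$. Other notation is local to each section.

The compact operator $T$ defined by $\langle T\phi,\chi\rangle=\int f'(U)\phi\chi$ has the eigenvalue $p-1$ on $\mathbb RU$. It has the eigenvalue $1$ on the span of the $N+1$ parameter derivatives of $U_{x,\varepsilon}$ at $(0,1)$. All its other eigenvalues are less than $1$ [Re, BE]. Approximating these eigenfunctions, we fix orthonormal $Z_0,\dots,Z_{N+1}\in C_c^\infty(\mathbb R^N)$, with $Z_0$ close to $U/\|U\|$, such that:

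- **(Z1)** $\langle T\phi,\phi\rangle\le\theta_0\|\phi\|^2$ on $\{Z_0,\dots,Z_{N+1}\}^\perp$, for some $\theta_0<1$.
- **(Z2)** The matrix pairing $Z_1,\dots,Z_{N+1}$ with the parameter derivatives is invertible, and so is the matrix obtained by adding $Z_0$ and $U$.
- **(Z3)** The compression of $1-T$ to $\{Z_1,\dots,Z_{N+1}\}^\perp$ is invertible.

Lemma 6 shows that every solution of large energy changes sign, so we need not track signs elsewhere.

## 2. Proof of Theorem B

Here $N\in\{4,5\}$, so $p>3$ and $s:=4/\alpha\in(1,2]$. Replacing $u$ by $-u$ if necessary, we assume $a>\lambda_1$.

### 2.1 The limit problem

Let $I_a(u)=\|u\|^2-a|u|_2^2$. Let $X$ be the span of the eigenfunctions with eigenvalue at most $a$, and $P$ the projection onto $X$. Let $G$ denote both the operator $(-\Delta-a)^{-1}(1-P)$ and its kernel. We use the standard bounds
$$|G(x,y)|+|x-y||\nabla G(x,y)|\le C|x-y|^{-\alpha},\qquad G(x,y)\ge c|x-y|^{-\alpha}-C, \tag{1}$$
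the second on compact subsets of $\Omega$. The form $\iint G\,d\nu\,d\nu$ is positive definite on compactly supported signed measures of finite energy. Indeed it is nonnegative and vanishes only on $X$, which consists of analytic functions.

Minimize $I_a$ over $\{w\in H:|w|\le1\}$. The minimum is negative and is attained at some $w\ge0$. This $w$ solves the obstacle problem with upper obstacle $1$ and right side $aw$. By the Lewy–Stampacchia inequality, $0\le-\Delta w\le aw$, with equality on the right where $w<1$.

A multiple $w_*\in C^1(\overline\Omega)$ of $w$ therefore satisfies
$$(-\Delta-a)w_*=-\mu_*,\qquad c\operatorname{dist}(\cdot,\partial\Omega)\le w_*\le\theta,$$
where $\mu_*$ is a probability measure with bounded density, supported in $\{w_*=\theta\}$. Put $K=\{w_*\ge\theta/2\}$ and $\xi_*=Pw_*\ne0$. Then $w_*=\xi_*-G\mu_*$ and $I_a(w_*)=-\theta$.

For $\xi\in X$ and a measure $\mu\ge0$ on $K$, define
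$$Q(\xi,\mu)=I_a(\xi)+2\int\xi\,d\mu-\iint G\,d\mu\,d\mu .$$
Expanding about $\mu_*$ gives
$$Q(\xi_*,\mu)=2\int w_*\,d\mu-\theta-\iint G\,d(\mu-\mu_*)^{\otimes2}\le\theta\,\mu(K)^2, \tag{2}$$
with equality only for $\mu=\mu_*$.

The form $\mathcal L(w)=I_a(w)+\theta^{-1}\int w^2d\mu_*$ has the positive null solution $w_*$. So it is nonnegative, with kernel $\mathbb Rw_*$. Let $w_\xi\in C^1(\overline\Omega)$ minimize $\mathcal L$ on $\{Pw=\xi\}$. It is linear in $\xi$, satisfies $w_\xi=\xi-\theta^{-1}G(w_\xi\mu_*)$, and $w_{\xi_*}=w_*$.

Let $X_1$ be a complement of $\mathbb R\xi_*$ in $X$, possibly $\{0\}$. For $\zeta\in X_1$ put $e_\zeta=1+w_\zeta/\theta$. Then
$$Q(\xi_*+\zeta,e_\zeta\mu_*)=\mathcal L(w_\zeta)+\theta\int e_\zeta^2\,d\mu_* .$$
Since $s\le2$, for small $\zeta$ we get
$$F_*(\zeta):=Q(\xi_*+\zeta,e_\zeta\mu_*)\big/\|e_\zeta\|^2_{L^s(\mu_*)}\ge\theta+c|\zeta|^2,\qquad F_*(0)=\theta .$$
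So $F_*$ is uniformly convex on a ball $|\zeta|\le\delta$. We fix $\delta$ small, depending only on $\Omega$ and $a$; one more smallness condition appears in (11).

### 2.2 The discrete problem

Put $n(m)=(k^{-1}\sum m_i^s)^{1/s}$. Let $\mathcal Y$ be the set of $y=(x_i,m_i)_{i=1}^k$ with distinct $x_i\in K$, $m_i\ge0$ and $\frac12\le n(m)\le2$. Write $d_{ij}=|x_i-x_j|$ and
$$m_i^\zeta=m_ie_\zeta(x_i),\qquad \mu_y^\zeta=\frac1k\sum m_i^\zeta\delta_{x_i},\qquad d(y,y')=\frac1k\sum\|m_i\delta_{x_i}-m_i'\delta_{x_i'}\|_{TV}\le4 .$$
Let $Q'$ be $Q$ with the diagonal omitted from the double integral. Define
$$F_0(\zeta,y)=\frac{Q'(\xi_*+\zeta,\mu_y^\zeta)}{n(m^\zeta)^2},\qquad \bar F_0(y)=\min_{|\zeta|\le\delta}F_0(\zeta,y),$$
$$v_i^\zeta=\xi_*+\zeta-\frac1k\sum_{j\ne i}G(\cdot,x_j)m_j^\zeta .$$
By (1), $\bar F_0$ and $v_i^\zeta|_K$ are bounded above, and
$$\frac1k\sum_{j\ne i}|G(x,x_j)|m_j\le C(1+|v_i^\zeta(x)|)\qquad(x\in K). \tag{3}$$
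Using a metric for weak convergence of measures, set
$$\mathfrak e(y)=\operatorname{dist}(\mu_y^0,\mu_*)+\max_i\big(|m_i-1|+|v_i^0(x_i)-\theta|\big).$$

**Lemma 1.** *Let $y=y_k\in\mathcal Y$ and $k\to\infty$.*

*(a) If $\liminf F_0(0,y)\ge\theta$, then $\mu_y^0\to\mu_*$, $k^{-1}\sum|m_i-1|^s\to0$, and $F_0(\cdot,y)\to F_*$ in $C^2$.*

*(b) If $\mathfrak e(y)\to0$, then (a) applies, $\min_iw_*(x_i)\to\theta$, and*
$$\lim_{\varrho\to0}\limsup_k\max_i\frac1k\sum_{j:\,0<d_{ij}<\varrho}d_{ij}^{-\alpha}=0. \tag{4}$$

*(c) We have $\mathfrak e(y)\to0$ provided that*
$$\bar F_0(y')\le\bar F_0(y)+k^{-1/4}\big(d(y,y')+1/k\big)\quad\text{for all }y'\in\mathcal Y. \tag{5}$$

*Proof.* (a) Pass to a subsequence with $\mu_y^0\to\mu$ and $n(m)\to n$. The diagonal mass $k^{-2}\sum m_i^2$ tends to $0$ because $s>1$. Lower semicontinuity of $G$ and (2) give
$$\theta n^2\le Q(\xi_*,\mu)\le\theta\mu(K)^2\le\theta n^2 .$$
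Hence $\mu=\mu_*$, $n=1$, and the off-diagonal $G$-energies converge. Uniform convexity of $L^s$ gives the claim about $m_i$. By semicontinuity and convergence of total mass, the positive off-diagonal measures $(G+C)\mu_y^0\otimes\mu_y^0$ converge weakly to $(G+C)\mu_*\otimes\mu_*$. This gives the $C^2$ convergence.

Whenever (a) applies and $\zeta\to0$, for fixed small $\varrho$ we have, uniformly in $i$ and $x$,
$$v_i^\zeta(x)=w_*(x)-\frac1k\sum_{j\ne i}\chi\Big(\frac{|x-x_j|}\varrho\Big)G(x,x_j)m_j^\zeta+O(\varrho^2)+o(1). \tag{6}$$
Here $\chi$ is a cutoff equal to $1$ on $[0,1]$. The summands are nonnegative, so $v_i^\zeta\le\theta+o(1)$.

(b) Averaging $m_iv_i^0(x_i)\to\theta$ over $i$ shows that $F_0(0,y)\to\theta$. Now use (6) at $x=x_i$, together with (1).

(c) Take independent points with law $\mu_*$ and weights $1$. The expectation of $F_0(0,\cdot)$ is at least $\theta$, so $\sup\bar F_0\ge\theta-o(1)$ by (a). By (5), part (a) applies to $y$. In particular the minimizer $\zeta$ of $F_0(\cdot,y)$ tends to $0$.

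Fix any index $i=i_k$, and write $M=m_i^\zeta$ and $v=v_i^\zeta(x_i)$. Since $\int v_i^\zeta d\mu_*\to\theta$, there is $x\in K$ with $v_i^\zeta(x)\to\theta$. Let $y'$ arise from $y$ by replacing $(x_i,m_i)$ with $(x,1/e_\zeta(x))$.

By (3) and $m_i^s=o(k)$, we have $F_0(0,y')\ge F_0(0,y)-o(1)$. So (a) applies to $y'$ as well. The numerator of $F_0(\zeta,\cdot)$ changes by $\frac2k(v_i^\zeta(x)-Mv)$, and $n(m^\zeta)^s$ changes by $(1-M^s)/k$. Consequently $\Delta:=(1+M^s+M|v|)/k\to0$, and
$$F_0(\zeta,y')-F_0(\zeta,y)=\frac2k\Big[\theta\Big(\frac{M^s}s-M+1-\frac1s\Big)+M(\theta-v)\Big]+o(\Delta).$$
By (3), $\nabla_\zeta F_0(\zeta,y')=O(\Delta)$. Uniform convexity then gives $\bar F_0(y')\ge F_0(\zeta,y')-C\Delta^2$.

Thus (5) bounds the bracket above by $o(1+M^s+M|v|)$. Its first term is nonnegative, vanishes only at $M=1$, and grows like $M^s$. Also $v\le\theta+o(1)$. Hence $M\to1$ and $v\to\theta$. By (3) we may replace $\zeta$ by $0$ in these limits. ∎

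Choose $\eta_k\to0$ such that (5) implies $\mathfrak e(y)<\eta_k$, and put
$$\mathcal A=\{y\in\mathcal Y:\mathfrak e(y)\le\eta_k\}.$$
For large $k$, Lemma 1 shows that $\mathcal A$ is compact in $\mathbb R^{(N+1)k}$ and that every solution of (5) is an interior point.

On $\mathcal A$ we have $\sum_{j\ne i}d_{ij}^{-\alpha}\le Ck$ and $\min d_{ij}\gg k^{-1/\alpha}$. The function $F_0(\cdot,y)$ is uniformly convex, with minimizer $\zeta(y)=o(1)$. The first bound makes $F_0$ and $\nabla_\zeta F_0$ $C$-Lipschitz on $\mathcal A$ for the distance $d$. Hence so are $\bar F_0$ and $\zeta(y)$.

### 2.3 The approximate solution

We parametrize the scale of $U_i=U_{x_i,\varepsilon_i}$ by $q_i=\int_{\mathbb R^N}U_i^{p-1}=c\varepsilon_i^{\alpha/2}$, and put $\mathcal D_i=q_i\partial_{q_i}$. Let $\ell(q)=\log(1/q)$ if $N=4$, and $\ell(q)=q^{-2/3}$ if $N=5$. For a constant $\kappa>0$,
$$\frac b2\int_{B(x_i,1)}U_i^2=\psi(q_i)+O(q_i^2),\qquad\psi(q):=\kappa q^2\ell(q).$$
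For $\sigma\in[\theta/2,2\theta]$, define $t=t(\sigma)$ by $\psi'(t)=k\sigma t$. Put
$$h=kt,\qquad\varepsilon=t^{2/\alpha},\qquad r_*=Lk^{-1/\alpha},\qquad\vartheta=k^{-2/3},$$
where $L$ is a large constant, fixed in (11). Then $t$ decreases with $\sigma$, and $\ell(t)\asymp k$. For $N=5$, $t\asymp k^{-3/2}$; for $N=4$, $t$ is exponentially small. In both cases $h^{p-2}$, $r_*^2$ and $\varepsilon/r_*$ are $O(\vartheta)$.

Take centres $x_i$ from a point of $\mathcal A$, charges $0\le q_i\le2t$, and $\xi\in X$ with $|\xi|\le Ch$. A bubble with $q_i=0$ is absent. Put $r_i=|x-x_i|$ and $B_i=B(x_i,r_*)$; the doubled balls are disjoint. Define
$$W_i=G(U_i^{p-1}),\qquad\omega_i=W_i-U_i,\qquad W=\sum W_i-\xi,\qquad V=\sum U_i .$$
Let $\bar U_i\in H$ solve $\Delta\bar U_i=\Delta U_i$. Then $U_i-\bar U_i$ is harmonic and $O(q_i)$, and
$$W_i=\bar U_i+aG\bar U_i-P\bar U_i. \tag{7}$$
Let $\partial$ denote $\mathcal D_i$ or a component of $\varepsilon_i\nabla_{x_i}$. From (1), (7) and $|\partial U_i|\le CU_i\le Cq_i(\varepsilon_i+r_i)^{-\alpha}$ we get
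$$|W_i|+|\partial W_i|\le CU_i,\qquad|\omega_i|+|\partial\omega_i|\le Cq_i\ell(q_i)\le Ch. \tag{8}$$
The first moment of $U_i^{p-1}$ is $O(q_i\varepsilon)$, and $U_i^{p-1}\le Cq_i\varepsilon^2r_i^{-N-2}$. Hence
$$W_i=q_i\big(G(\cdot,x_i)+O(\varepsilon r_i^{-\alpha-1})\big),\qquad\int U_i^{p-1}W_j=q_iq_j\big(G(x_i,x_j)+O(\varepsilon d_{ij}^{-\alpha-1})\big). \tag{9}$$
The same error bounds hold after applying $\mathcal D_i$ or $\mathcal D_j$.

Outside $\bigcup B_i$ we have $V+|W|\le Ch$. In $B_i$, both $V$ and $W$ equal $U_i+O(h)$. So the error $\mathcal E=f(W)-\sum U_i^{p-1}$ satisfies $|\mathcal E|+|W|1_{\cup B_i}\le C\Theta$, where
$$\Theta=h^{p-1}+h\sum1_{B_i}U_i^{p-2}+t\sum1_{B_i}r_i^{-\alpha}.$$
Direct integration gives $\int_{B_i}U_i^{p-2}\le Cq_ih^{p-3}$, and therefore
$$\int_{B_i}\Theta\le C\vartheta t,\qquad\int_\Omega\Theta\le C\vartheta h,\qquad\int_{\Omega\setminus B_j}\Theta U_j\le C\vartheta hq_j. \tag{10}$$

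We call the data *full* if they come from $y\in\mathcal A$ and $(\sigma,\zeta)\in\mathcal B:=[\theta/2,2\theta]\times\{|\zeta|\le\delta\}$ through
$$q_i=t\,m_i^\zeta/n(m^\zeta),\qquad\xi=h(\xi_*+\zeta)/n(m^\zeta).$$
The map $(\sigma,\zeta,y)\mapsto(x,q,\xi)$ is a $C^1$ change of coordinates, and $t=n(q)$.

For full data, (4) and (9) give $W/h=-w_*+O(\delta+L^{-\alpha})+o(1)$ outside the balls. Near $\partial\Omega$ this holds in $C^1$. The constant in $O(\cdot)$ depends only on $\Omega$ and $a$. We fix $\delta$ and $L$ so that
$$W\le-\tfrac12hw_*\quad\text{outside }\textstyle\bigcup B_i. \tag{11}$$
For full data, $E(W)$ therefore equals
$$\tilde E=\tfrac12I_a(W)-\tfrac{b-a}2\int_{\cup B_i}(W^+)^2-\tfrac1p|W|_p^p .$$
For general data, define $R$ by
$$\tilde E=c_*\#\{i:q_i>0\}+\tfrac12Q'\Big(\xi,\sum q_i\delta_{x_i}\Big)-\sum\psi(q_i)+R .$$
It is continuous up to $q_j=0$, and it vanishes when $q=0$ and $\xi=0$.

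**Lemma 2.** *We have $|\partial_{q_j}R|+|\nabla_\xi R|\le C\vartheta h$. If $N=4$ and the data are full, then also*
$$\Big|\Big(\sum\mathcal D_j+\xi\cdot\nabla_\xi-2\Big)R\Big|\le k^C\varepsilon h^2 .$$

*Proof.* Since $I_a(W)=I_a(\xi)+\sum_{i,j}\int U_i^{p-1}W_j$, we have $R=R_1+R_2-R_3$, where
$$R_1=-\frac1N\sum\int_{\mathbb R^N\setminus\Omega}U_i^p+\sum\Big(\int U_i^{p-1}\xi-q_i\xi(x_i)\Big)-\frac12\sum_{i\ne j}\Big(\int U_i^{p-1}W_j-q_iq_jG(x_i,x_j)\Big),$$
$$R_2=\sum\Big(\psi(q_i)-\frac12\int_\Omega U_i^{p-1}\omega_i\Big)-\frac{b-a}2\int_{\cup B_i}(W^+)^2,$$
$$R_3=\int_\Omega\Big[\frac1p|W|^p-\sum\Big(\frac1pU_i^p+U_i^{p-1}(W-U_i)\Big)\Big].$$

*The term $R_1$.* By (9), its derivatives in $q_j$ and $\xi$ are $O(h\varepsilon/r_*)$.

*The term $R_3$.* We have
$$\mathcal D_jR_3=\int\big[\mathcal E\,\mathcal D_jW_j-f'(U_j)(W-U_j)\mathcal D_jU_j\big].$$
In $B_j$, Taylor's formula and (8) bound the integrand by $C(h^2U_j^{p-2}+h^{p-1}U_j)$. Outside $B_j$ we have $U_j\le Ch$, and the integrand is at most $CU_j(h^{p-1}+h\sum_{i\ne j}1_{B_i}U_i^{p-2})$. Integrating gives $|\mathcal D_jR_3|\le Cq_jh^{p-1}$. Also $|\nabla_\xi R_3|\le C|\mathcal E|_1\le Ch^{p-1}$. These bounds prove both assertions for $R_1$ and $R_3$.

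*The term $R_2$.* By (7) and the symmetry of $G$,
$$\int_\Omega U_j^{p-1}\omega_j=a|\bar U_j|_2^2+a^2\int\bar U_jG\bar U_j-a|P\bar U_j|_2^2-\int_\Omega U_j^{p-1}(U_j-\bar U_j+P\bar U_j). \tag{12}$$
Since $N<6$, this is $a\int_\Omega U_j^2+O(q_j^2)$. Both $\frac b2\int_\Omega U_j^2$ and $\frac b2\int_{B_j}U_j^2$ equal $\psi(q_j)+O(k^{1/3}q_j^2)$. These expansions persist under $\mathcal D_j$, and $k^{1/3}q_j\le2\vartheta h$. By (8) and (10),
$$\int_{\cup B_i}W^+\mathcal D_jW_j=\int_{B_j}U_j\mathcal D_jU_j+O(\vartheta hq_j).$$
The main terms cancel, so $\mathcal D_jR_2=O(\vartheta hq_j)$. By (10), $\nabla_\xi R_2=O(\vartheta h)$.

Finally let $N=4$, and write a hat for the action of $\mathcal D_j-1$. Then
$$\hat U_j=-\frac{2\varepsilon_j^2}{\varepsilon_j^2+r_j^2}U_j=O(t\varepsilon r_j^{-3}),$$
and (7) gives $\hat\omega_j=O(t\varepsilon/r_j)$. So $\mathcal D_j-2$ applied to (12) gives $2a\int_{\mathbb R^4}U_j\hat U_j+O(t^2\varepsilon)$. The operator in the lemma, applied to $\frac12\int_{\cup B_i}(W^+)^2$, gives
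$$\int_{\cup B_i}W^+\sum_j\hat W_j=\sum_j\int_{\mathbb R^4}U_j\hat U_j+O(k^C\varepsilon h^2).$$
An explicit integration shows $b\int_{\mathbb R^4}U_j\hat U_j=-\kappa q_j^2=(\mathcal D_j-2)\psi(q_j)$. So the main terms cancel again. ∎

### 2.4 Reduction, uniformly in $k$

**Lemma 3.** *For large $k$ there is a $C^1$ function $\Phi$ near $\mathcal B\times\mathcal A$ whose critical values are critical values of $E$. The difference $\Phi-E(W)$ and its derivatives $t\partial_t$ and $\nabla_\zeta$ are $O(\vartheta^2h^2)$.*

*Proof.* **The error.** The function $r_*^{-2}\sum1_{B_i}$ has bounded Newtonian potential. By Schur's test, $r_*^{-2}\sum\int_{B_i}\phi^2\le C\|\phi\|^2$. Hardy's inequality in each ball then gives
$$\sum\int_{B_i}\frac{\phi^2}{r_i^2}+\int V^{p-2}\phi^2\le C\|\phi\|^2\qquad(\phi\in H). \tag{13}$$
Estimate the second term of $\Theta$ in $L^{p'}$ and the third by (13). This yields
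$$\|\Theta\|_{H^{-1}}\le C\big(h^{p-1}+htk^{1/p'}+(kt^2r_*^{6-N})^{1/2}\big)\le C\vartheta h .$$
For $\phi\perp X$ we therefore have
$$E'(W)\phi=-\int(\mathcal E+(b-a)W^+)\phi=O(\vartheta h\|\phi\|).$$

**The linear operator.** Let $Z_{il}=(Z_l)_{x_i,\varepsilon_i}$ for $1\le l\le N+1$. Let $H'$ be the orthogonal complement of $X$ and all the $Z_{il}$. Since $|\bigcup B_i|\to0$, the projection of any fixed function onto the span of the $Z_{il}$ tends to $0$. We claim that the form $I_a(\phi)-\int f'(W)\phi^2$ defines a uniformly invertible operator on $H'$.

Take cutoffs $\chi_i$ supported in $B_i$ and equal to $1$ on $\frac12B_i$. By (13), $\sum\|\chi_i\phi\|^2\le C\|\phi\|^2$. For every $\tau>0$,
$$\Big|f'(W)-\sum\chi_i^2f'(U_i)\Big|\le\tau V^{p-2}+C_\tau h^{p-2}.$$
Approximate $T$ within $\tau$ by a symmetric finite rank operator with range in $C_c^\infty$, and let $T_i$ be its rescaled copies. For large $k$, the operator associated with $f'(W)$ is then within $C\tau$ of $\sum T_i$. The $T_i$ act in mutually orthogonal blocks supported in the $B_i$.

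Suppose unit vectors $\phi_k\in H'$ violate the claim. Their weak limit lies in $X^\perp$ and solves $-\Delta\phi=a\phi$, so it is zero. Thus $|\phi_k|_2\to0$. But by (Z3), the compression of $1-\sum T_i$ to $\{Z_{il}\}^\perp$ is bounded below independently of small $\tau$. This contradiction proves the claim.

**The correction.** Consider the ball $\|\phi\|\le C\vartheta h$ and the map
$$\phi\mapsto f(W+\phi)-f(W)-f'(W)\phi+(b-a)\big((W+\phi)^+-W^+\big)\in H^{-1}.$$
Its Lipschitz constant is $o(1)$. This follows from (13), and from (11), which gives $|\{W+\phi>0\}|\to0$.

The contraction principle yields $\phi\in H'$, locally Lipschitz in the data, such that $u=W+\phi$ satisfies
$$\nabla E(u)=\sum c_{il}Z_{il}+\xi',\qquad\xi'\in X,\qquad\|\phi\|+|c|_{\ell^2}\le C\vartheta h .$$
Set $\Phi=E(u)$. Then $\Phi-E(W)=O(\vartheta^2h^2)$. Differentiating the orthogonality conditions shows that, for any variation of the data,
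$$\dot\Phi=E'(u)\dot W-\sum c_{il}\langle\dot Z_{il},\phi\rangle. \tag{14}$$
This holds almost everywhere and the right side is continuous, so $\Phi\in C^1$.

At a critical point of $\Phi$, apply (14) to the variations $\partial$ in (8). Since $\partial W_j\perp X$, this gives a homogeneous linear system for $c$. By (Z2) and (8), its diagonal blocks are uniformly invertible and its off-diagonal row sums are $O(th)$. Hence $c=0$. Varying $\xi$ then gives $\xi'=0$.

**The derivatives.** For $t\partial_t$ and $\nabla_\zeta$ we have $\dot W=\sum\beta_j\mathcal D_jW_j-\dot\xi$, with $|\beta_j|\le C$ and $|\dot\xi|\le Ch$. The last term of (14) is $O(\vartheta^2h^2)$. Moreover,
$$(E'(u)-E'(W))\dot W=\int\Big[\phi\sum\beta_jf'(U_j)\mathcal D_jU_j-(f(u)-f(W))\dot W-(b-a)(u^+-W^+)\dot W\Big].$$
We have $|\sum\beta_jf'(U_j)\mathcal D_jU_j-f'(W)\dot W|\le C\Theta$. In the balls, $|\dot W|\le C\Theta$. Outside them, $u>0$ forces $|\dot W|\le Chw_*\le C|\phi|$, by (11). So the integrand is at most
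$$C\big(\Theta|\phi|+(1+V+|\phi|)^{p-2}\phi^2\big),$$
and its integral is $O(\vartheta^2h^2)$. ∎

### 2.5 A critical point of $\Phi$

Put $A(\sigma)=\frac12\sigma h^2-k\psi(t)$. The definition of $t$ gives $A'=h^2/2>0$. Define $F$ by
$$\Phi=kc_*+\tfrac12h^2F-k\psi(t)=kc_*+A(\sigma)+\tfrac12h^2(F-\sigma).$$
By Lemma 3, $F=F_0+\rho+O(\vartheta^2)$, where
$$\tfrac12h^2\rho=R+k\psi(t)-\sum\psi(q_i).$$
The difference $k\psi(t)-\sum\psi(q_i)$ vanishes for $N=5$ and equals $\kappa\sum q_i^2\log(q_i/t)$ for $N=4$.

By Lemma 2, $|\rho|\le C\vartheta$, and $\rho$ is $C\vartheta$-Lipschitz in $\sigma$ and $\zeta$. It is also $C\vartheta$-Lipschitz in $y$ for the distance $d$. To pass from $y$ to $y'$, lower to zero the charges of the at most $k\,d(y,y')$ particles that move. Then move their empty balls, and finally adjust all charges and $\xi$. Lemma 2 controls the first and last steps. Moving one empty ball changes $R$ by $O(h^2r_*^N)=O(\vartheta h^2/k)$.

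Put $\vartheta_1=\vartheta$ if $N=5$, and $\vartheta_1=\vartheta^2$ if $N=4$. Lemmas 2 and 3 give
$$t\partial_t\Phi=h^2\big(F-\sigma+O(\vartheta_1)\big),\qquad\nabla_\zeta\Phi=\tfrac12h^2\big(\nabla_\zeta F_0+O(\vartheta)\big). \tag{15}$$
Since $F$ is close to $\theta$, the function $\Phi$ strictly increases in the outward direction on each face of $\mathcal B$.

For $y\in\mathcal A$ let
$$\bar F(y)=\bar F_0(y)+\rho(\bar F_0(y),\zeta(y),y).$$
At a critical point of $\Phi(\cdot,y)$, (15) gives $\zeta=\zeta(y)+O(\vartheta)$ and $\sigma=F+O(\vartheta_1)=\bar F_0(y)+O(\vartheta)$. Hence $F=\bar F(y)+O(\vartheta^2)$ there.

The ratio $|A''/A'|$ is $O(1)$ for $N=5$ and $O(k)$ for $N=4$, so $\vartheta_1^2|A''/A'|\le C\vartheta^2$. Consequently every critical value of $\Phi(\cdot,y)$ has the form
$$kc_*+A\big(\bar F(y)+O(\vartheta^2)\big). \tag{16}$$

The function $\bar F-\bar F_0$ is $C\vartheta$-Lipschitz on $\mathcal A$. Extend it to $\mathcal Y$ with the same constant by McShane's formula. Any $y$ with $\bar F(y)\ge\sup_{\mathcal Y}\bar F-k^{-5/4}$ satisfies (5), so it is interior to $\mathcal A$.

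Choose $y^*$ within $\frac12k^{-5/4}$ of this supremum, and let $c^\sharp=\min_{\mathcal B}\Phi(\cdot,y^*)$. This minimum is interior. Since $\vartheta^2=o(k^{-5/4})$, (16) shows that for $y\in\partial\mathcal A$ all critical values of $\Phi(\cdot,y)$ are less than $c^\sharp$.

Suppose $\Phi$ has no critical point in the compact set $\{\Phi\ge c^\sharp\}\subset\mathcal B\times\mathcal A$. A partition of unity gives a smooth vector field near this set that

- strictly increases $\Phi$;
- points strictly outward on the faces of $\mathcal B$;
- has no $y$-component near $\mathcal B\times\partial\mathcal A$.

A trajectory starting in $\mathcal B\times\{y^*\}$ cannot reach $\mathcal B\times\partial\mathcal A$. It therefore exits transversally through $\partial\mathcal B\times\mathcal A$ in finite time. The $\mathcal B$-component of the exit point defines a continuous retraction $\mathcal B\to\partial\mathcal B$, which is impossible.

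So $\Phi$ has a critical point. Its value is $kc_*+O(h^2)=kc_*+o(1)$. Together with Lemma 6 below, this proves Theorem B. ∎

## 3. A priori estimates

From now on $N\ge4$. For $2<q\le p$, let $(\mathrm P_q)$ be (P) with $p$ replaced by $q$. Its solutions belong to $C^2(\overline\Omega)$, and we extend them by zero.

**Lemma 4.** *Given $M$, there are $\nu\in(0,1)$, $r_0$ and $C$ such that every solution of $(\mathrm P_q)$ with $\|u\|\le M$ satisfies*
$$\int_{B_{\nu r}(x)}u^2\le Cr^{-N-2}\Big(\int_{B_r(x)}|u|\Big)^2\qquad(x\in\mathbb R^N,\ r\le r_0).$$

*Proof.* All balls are centred at $x$. Let $\mathbf n$ be the outer normal. For small $r$ there is $y$ with $|y-x|\le10r$ and $(z-y)\cdot\mathbf n(z)\le0$ on $\partial\Omega\cap B_{2r}$. If this set is empty, take $y=x$. Otherwise take $y=z_0+8r\,\mathbf n(z_0)$ for a point $z_0$ in it.

Multiply the equation by $\varphi\,((z-y)\cdot\nabla u+\frac\alpha2u)$, where $\varphi$ is a cutoff between $B_r$ and $B_{2r}$. The boundary term has a favourable sign, and $N/q\ge\alpha/2$. So
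$$\min(a,b)\int_{B_r}u^2\le C\int_{B_{2r}\setminus B_r}\big(|\nabla u|^2+r^{-2}u^2+|u|^q\big). \tag{17}$$

Suppose $\int|u|^p$ over $B_{4r}\setminus B_{r/4}$ is below a small dimensional constant. Let $\chi=\chi_0^{(N+2)/2}$, where $\chi_0$ is a cutoff in this annulus equal to $1$ on $B_{2r}\setminus B_r$. Test the equation with $\chi^2u$, absorb the critical term, and use Hölder's inequality:
$$\|\chi u\|^2\le Cr^{-2}\int\chi^{\frac{2N}{N+2}}u^2\le Cr^{-2}|\chi u|_p^{\frac{2N}{N+2}}\Big(\int_{B_{4r}}|u|\Big)^{\frac4{N+2}}.$$
Hence the right side of (17) is at most $Cr^{-N-2}(\int_{B_{4r}}|u|)^2$.

Among a number of radii $16^{-i}r/4$ bounded in terms of $M$, one satisfies the smallness assumption. Apply the estimate at that radius. ∎

**Lemma 5.** *Let $u_n\ne0$ solve $(\mathrm P_{q_n})$, with $q_n\to p$ and $\sup\|u_n\|<\infty$.*

*(a) If $(a,b)\notin\Sigma$, then $\liminf|u_n|_2>0$.*

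*(b) If $N\ge7$, a subsequence converges strongly in $H$.*

For $a=b$, part (b) is the compactness theorem of [DS].

*Proof.* (a) Suppose $|u_n|_2\to0$, and put $v_n=u_n/|u_n|_2$. Lemma 4 and a finite covering give $|v_n|_1\ge c$. We have
$$-\Delta v_n=g(v_n)+|u_n|^{q_n-2}v_n .$$
Since $2(p-2)\le p$, for every $\tau>0$,
$$|u_n|^{q_n-2}|v_n|\le\tau(v_n^2+1)+C_\tau|u_n|^p .$$
Because $u_n\rightharpoonup0$, weak limits of $|u_n|^p\,dx$ are purely atomic [Li]. So along a subsequence, $|u_n|^{q_n-2}v_n$ converges to a purely atomic measure $\mu$.

The Green operator is compact on $L^1$. Hence $v_n\to v$ in $L^1$, with $0\ne v\in L^2$ and $-\Delta v=g(v)+\mu$ in the very weak Dirichlet sense.

Test with $\varphi((\cdot-x)/r)$, where $x\in\Omega$, $\varphi\in C_c^\infty(B_1)$ and $\varphi(0)=1$. The left side is $O(r^{N/2-2}|v|_{L^2(B_r(x))})\to0$. So $\mu$ has no atom in $\Omega$. Thus $v\in H$ and $-\Delta v=g(v)$, contradicting $(a,b)\notin\Sigma$.

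(b) Along a subsequence, $u_n$ converges in $L^1$ to a solution of (P), which is bounded by some $M_0$. Let $m(r)$ be the mean of $|u_n|$ over $B_r(x)$. In $\mathbb R^N$ we have $-\Delta|u_n|\le C(1+|u_n|^{p-1})$. Since $p<3$, the mean value inequality, Hölder's inequality and Lemma 4 give
$$-m'(r)\le Cr+Cr^{1-N}\int_{B_r(x)}|u_n|^{p-1}\le Cr+Cr^{2-p}m(r/\nu)^{p-1}.$$
As $2-p>-1$, we can choose $r_1\le\nu r_0$ with
$$C\int_0^{r_1}\big(r+r^{2-p}(M_0+2)^{p-1}\big)\,dr<1 .$$
For large $n$ and all $x$, we have $m\le M_0+1$ on $[r_1,r_1/\nu]$. By continuity, $m<M_0+2$ on $(0,r_1]$. So $|u_n|\le M_0+2$, and elliptic estimates finish the proof. ∎

**Lemma 6.** *The solutions of (P) that do not change sign are uniformly bounded.*

*Proof.* Let $u>0$ be a solution; the negative case is symmetric. Testing with the first eigenfunction gives $|u|_1\le C$. We use two known facts about nonlinearities such as $bu+u^{p-1}$, whose quotient by $u^{p-1}$ decreases to a positive limit.

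- Moving planes give $u\le C|u|_1$ in a fixed neighbourhood of $\partial\Omega$ [FLN].
- If $B_{3r}\subset\Omega$ and $\max_{B_r}u\ge1$, then $\max_{B_r}u\cdot\min_{B_{2r}}u\le C(r)$ [LZ].

The first fact, boundary gradient estimates and Pohozaev's identity give $|u|_2\le C|u|_1$.

Suppose $M=\max u=u(x)\to\infty$ along a sequence of solutions. Then $x$ stays in a compact subset of $\Omega$. Superharmonicity gives $u\ge c|u|_1$ on compact sets, so the second fact yields $M|u|_2\le C$.

The functions $v=M^{-1}u(x+M^{-2/\alpha}\,\cdot)$ therefore satisfy $\int v^2\le CM^{(8-2N)/\alpha}$. They subconverge locally to a positive superharmonic function on $\mathbb R^N$, which is at least $c(1+|y|)^{-\alpha}$. This contradicts the integral bound for every $N\ge4$. ∎

## 4. Proof of Theorem C

### 4.1 The linking at the origin

**Lemma 7.** *For $(a,b)\in\mathcal R$ there are $d\ge0$ and continuous positively homogeneous maps $\Gamma:\mathbb R^d\to H$ and $\pi:L^2(\Omega)\to\mathbb R^d$ such that*
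$$\pi\circ\Gamma=\mathrm{id},\qquad I(\Gamma\xi)\le-c\|\Gamma\xi\|^2,\qquad I(w)\ge c\|w\|^2\ \text{ if }w\in H,\ \pi(w)=0 .$$

*Proof.* Join a diagonal point to $(a,b)$ by a smooth path in $\mathcal R$, with functionals $I_\tau$, $0\le\tau\le1$. Let $Y$ be the span of so many first eigenfunctions that each $I_\tau(v+\cdot)$ is uniformly convex on $Y^\perp$.

The function $j_\tau(v)=\min_{w\perp Y}I_\tau(v+w)$ is $C^1$ in $(\tau,v)$ and positively $2$-homogeneous on $Y$. It has no nonzero critical point, since the path avoids $\Sigma$. By Euler's identity, all values near $0$ are regular values of its restriction to the unit sphere.

Write $Y=Y_-\oplus Y_+$, with $\pm j_0\ge\epsilon$ on the unit sphere of $Y_\pm$ and $\epsilon$ small. Choose a smooth time-dependent vector field $\mathcal V$ on the sphere with $\pm(\partial_\tau j_\tau+\mathcal V\cdot\nabla j_\tau)>0$ where $j_\tau=\pm\epsilon$. Its time-one map extends to a homogeneous homeomorphism $\varphi$ of $Y$, and $\pm j_1\circ\varphi>0$ on $Y_\pm\setminus\{0\}$.

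For $\xi\in Y_-\cong\mathbb R^d$, let $\Gamma\xi$ minimize $I$ on $\varphi(\xi)+Y^\perp$. Put $\pi=P_{Y_-}\circ\varphi^{-1}\circ P_Y$. Then $I<0$ on the range of $\Gamma$ and $I>0$ on $\pi^{-1}(0)$, except at $0$. Weak compactness makes these inequalities uniform. ∎

Fix $(a,b)\in\mathcal R$. Choose $t_0>0$ so that $(a+t,b+t)\in\mathcal R$ and the same $\Gamma,\pi$ work for all $|t|\le t_0$. Let $E_t=E-\frac t2|\cdot|_2^2$.

### 4.2 Alternating chains

A *chain* $\mathbf s$ consists of a scale $\varepsilon>0$ and points $x_1,\dots,x_k$ in increasing order on a line parallel to $e_1$. Chains form a manifold of dimension $k+N$. Put $U_i=U_{x_i,\varepsilon}$ and
$$W=\sum(-1)^iU_i,\qquad\delta_{ij}=\Big(\frac\varepsilon{|x_i-x_j|}\Big)^\alpha,\qquad\sigma=\sum_{i<k}\delta_{i,i+1}.$$
Let $\Lambda_iw=(\langle w,(Z_l)_{x_i,\varepsilon}\rangle)_{l=0}^{N+1}$. For $u\in H$ define
$$\rho(u,\mathbf s)=\sigma+\|u-W\|^2,\qquad\Psi(u,\mathbf s)=\big(\pi(u),\Lambda_1(u-W),\dots,\Lambda_k(u-W)\big).$$

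Jensen's inequality gives $\sum_i\delta_{i,i+n}\le n^{-\alpha}\sigma$. Since $\alpha\ge2$, it follows that
$$\sum_{i<j}\delta_{ij}\le2\sigma,\qquad\sum_{i<j,\ j-i\text{ even}}\delta_{ij}\le\frac\sigma2. \tag{18}$$

Suppose $\rho\le1/k$ and $k$ is large. By (18),
$$|u-(-1)^iU_i|_{L^p(B(x_i,\varepsilon))}\le Ck^{-1/2}. \tag{19}$$
So each $B(x_i,\varepsilon)$ meets $\Omega$. Jensen's inequality applied to the gaps, and Hölder's inequality applied to (18), now give
$$\varepsilon\le Ck^{-1-2/\alpha},\qquad\sum_{i\ne j}\delta_{ij}^{1-\nu}\le Ck^{-1+3\nu}\quad(0<\nu<1). \tag{20}$$

**Proposition 8.** *There are $\kappa>0$ and $0<\eta_k=o(1/k)$ such that $\rho(u,\mathbf s)\le1/k$ and $\Psi(u,\mathbf s)=0$ imply*
$$E_{t_0}(u)\ge kc_*+\kappa\rho(u,\mathbf s)-\eta_k .$$

*Proof.* It suffices to argue along subsequences of such pairs with $k\to\infty$. In this proof $g$ and $I$ refer to the parameters $(a+t_0,b+t_0)$. Put $w=u-W$, and let $J(u)=\frac12\|u\|^2-\frac1p|u|_p^p$ on $D^{1,2}(\mathbb R^N)$.

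**Step 1: small terms.** Let
$$M=\max U_i,\qquad V=\sum U_i,\qquad S=V-M,\qquad\Pi=\sum_{i\ne j}U_iU_j\ge VS .$$
Direct integration gives $|U_iU_j|_{p/2}\le C_\nu\delta_{ij}^{1-\nu}$. Since $2<p\le4$, (20) with small $\nu$ yields
$$\int\big(V^{p-2}S^2+VS^{p-1}\big)\le2\int\Pi^{p/2}=o(1/k). \tag{21}$$
On a fixed ball we have $\int U_i^2\le C\varepsilon^2|\log\varepsilon|$ and $\int U_iU_j\le C\varepsilon\delta_{ij}^{1-1/\alpha}$. By (20),
$$\sqrt k\,W\to0\quad\text{in }L^2_{\rm loc}(\mathbb R^N). \tag{22}$$

**Step 2: energy of the chain.** At each point, Taylor expansion about the largest bubble gives
$$|W|^p=\sum U_i^p+p\sum_{i\ne j}(-1)^{i+j}U_i^{p-1}U_j+O(V^{p-2}S^2+VS^{p-1}).$$
Also $\langle U_i,U_j\rangle=\int U_i^{p-1}U_j=(c_1+o(1))\delta_{ij}$, with $c_1>0$. By (18) and (21),
$$J(W)=kc_*-\sum_{i<j}(-1)^{i+j}\langle U_i,U_j\rangle+o(1/k)\ge kc_*+\frac{c_1}2\sigma-o(1/k).$$

**Step 3: first variation.** Let $r=\min|x-x_i|$. This is at least the distance to a line, which has codimension at least $3$. Hardy's inequality gives $\int w^2/r^2\le4\|w\|^2$.

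Since $M^{p-2}\le C/r^2$ and $|S|_p\to0$, we get $\int V^{p-2}w^2\le C\|w\|^2$. Moreover $|f(W)-\sum(-1)^iU_i^{p-1}|\le CV^{p-2}S$. By Cauchy–Schwarz and (21), $J'(W)w=o(1/k)$.

**Step 4: second variation.** Fix $\tau>0$ with $\theta_1=(1+\tau)\theta_0<1$. Then
$$\tfrac1p|W+w|^p-\tfrac1p|W|^p-f(W)w\le\tfrac{1+\tau}2f'(M)w^2+C_\tau(S+|w|)^{p-2}w^2 .$$
The last term integrates to $o(1/k)$.

Let $L=\log k$. The balls $B(x_i,L^2\varepsilon)$ are disjoint, and their union $\mathcal U$ has measure $o(1)$. Take cutoffs $\chi_i$ in these balls, equal to $1$ on $B(x_i,L\varepsilon)$, with $|\nabla\chi_i|\le1/(r\log L)$. Then $\Lambda_i(\chi_iw)=0$. Where $r\ge L\varepsilon$ we have $f'(M)\le CL^{-2}r^{-2}$. So (Z1) and Hardy's inequality give
$$\int f'(M)w^2\le\theta_0\sum\|\chi_iw\|^2+o(1/k)\le\theta_0\int_{\mathcal U}|\nabla w|^2+o(1/k).$$

**Step 5: conclusion.** Pass to a weak limit $v$ of $v_k=\sqrt k\,w$. By (22), $\sqrt k\,u\to v$ in $L^2_{\rm loc}$. Hence $v\in H$ and $\pi(v)=0$. Also $\int_{\mathcal U}|\nabla v_k|^2\le\|v_k-v\|^2+o(1)$. Combining the steps,
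$$k(E_{t_0}(u)-kc_*)\ge\frac{c_1}2k\sigma+\frac12I(v)+\frac{1-\theta_1}2\|v_k-v\|^2-o(1).$$
By Lemma 7, the right side is at least $\kappa k\rho-o(1)$ for a fixed $\kappa>0$. ∎

### 4.3 A cycle linking the chains

We define compact manifolds with corners $\mathcal M_j$. Each point of $\mathcal M_j$ determines a *configuration* of $k=2^j$ distinct weighted points in the ball of radius $4/3$ in $\mathbb R^{N+1}$.

Let $\mathcal M_1=S^N\times[\frac12,\frac32]^2$. The configuration of $(\omega,\beta_+,\beta_-)$ consists of the points $\pm\omega$ with weights $\pm\beta_\pm$. Recursively, let
$$\mathcal M_{j+1}=(S^N\times\mathcal M_j\times\mathcal M_j)\big/\big((\omega,z,z')\sim(-\omega,z',z)\big).$$
The configuration of $[\omega,z,z']$ is the union of $\omega+\frac14\operatorname{conf}(z)$ and $-\omega+\frac14\operatorname{conf}(z')$, with the same weights. The involution is free, and $\dim\mathcal M_j=N(k-1)+k$. Every configuration has unweighted barycentre $0$.

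We need the following property.

> $(*)$ Exactly one point of $\mathcal M_j$ has its configuration on a line parallel to $e_1$, with weights $-1,1,-1,\dots,1$ in increasing order. No nonzero tangent vector at that point preserves these conditions to first order.

This is clear for $j=1$. In general, the barycentres of the two halves differ by $2\omega$. So $\omega=\pm e_1$, and we choose the representative with $\omega=e_1$. Each half has even cardinality and must satisfy the same conditions. For a tangent vector we likewise get $\dot\omega\in\mathbb Re_1\cap e_1^\perp=\{0\}$. Induction proves $(*)$.

Fix a ball $B(x_0,3r_0)\subset\Omega$ and a cutoff $\chi$ in it, equal to $1$ on $B(x_0,2r_0)$. For large $R$, associate with $(y,\tau)\in\mathbb R^N\times\mathbb R$ the bubble with centre $x_0+r_0y$ and scale $e^{-R(2+\tau)}$. Thus each $z\in\mathcal M_j$ gives bubbles $\tilde U_1,\dots,\tilde U_k$ with signed weights $\beta_1,\dots,\beta_k$.

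On $\mathcal M=\mathcal M_j\times\{\xi\in\mathbb R^d:|\xi|\le1\}$ define
$$\gamma_R(z,\xi)=\Gamma\xi+\chi\sum_n\beta_n\tilde U_n .$$
Let $R\to\infty$ with $k$ fixed. Uniformly on $\mathcal M$, the bubbles concentrate. The mutual hyperbolic distances of their parameters (centre, scale) in the upper half-space tend to infinity. So they are asymptotically orthogonal, and
$$E_t(\gamma_R)=E_t(\Gamma\xi)+\sum_nJ(\beta_nU)+o_R(1).$$
We have $J(\beta U)\le c_*$, with equality only for $|\beta|=1$. Hence, for some $c_2>0$ independent of $k$, for large $R$ and all $|t|\le t_0$,
$$E_t\circ\gamma_R\le kc_*+\eta_k\ \text{ on }\mathcal M,\qquad E_t\circ\gamma_R\le kc_*-c_2\ \text{ on }\partial\mathcal M. \tag{23}$$
Let $\mathcal H$ be the class of maps $\mathcal M\to H$ homotopic to $\gamma_R$, relative to $\partial\mathcal M$, within $\{E_{t_0}<kc_*+\kappa/(2k)\}$.

**Proposition 9.** *If $k=2^j$ is large and then $R$ is large, every $\gamma\in\mathcal H$ satisfies $\max E_{t_0}\circ\gamma\ge kc_*-\eta_k$.*

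*Proof.* Consider the map $\Psi(\gamma(z,\xi),\mathbf s)$ on the open set where $(z,\xi)\notin\partial\mathcal M$ and $\rho<1/k$. Domain and target both have dimension $d+k(N+2)$. By Proposition 8, it suffices to find a zero.

Along a homotopy, the set $\{\rho\le1/k\}$ is compact. Indeed, the homotopy has compact image in $L^p$, so (19) bounds $\varepsilon$ below. The centres are bounded and the gaps are at least $\varepsilon$. By Proposition 8 and (23), no zero has $\rho=1/k$ or $(z,\xi)\in\partial\mathcal M$. So the degree modulo 2 is defined and constant on $\mathcal H$.

We compute it for $\gamma_R$. Below, $o_k(1)$ denotes a quantity that is small for large $k$, uniformly in large $R$.

*Matching the bubbles.* Let $\rho\le1/k$, and rescale $B(x_i,\varepsilon)$ to the unit ball $B_1$. The contribution of $\Gamma\xi$ is $o_k(1)$ in $L^1(B_1)$. The map $(\beta,y,\epsilon)\mapsto\beta U_{y,\epsilon}\in L^1(B_1)$, for $\frac12\le|\beta|\le\frac32$, is continuous and injective. It tends to $0$ as $(y,\epsilon)$ leaves compact sets. So all but at most one of the $\tilde U_n$ contribute $o_R(1)$.

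By (19), exactly one bubble, with weight $\beta$, centre $\tilde x$ and scale $\tilde\varepsilon$, satisfies
$$m_i:=\Big((-1)^i\beta-1,\ \frac{\tilde x-x_i}\varepsilon,\ \frac{\tilde\varepsilon}\varepsilon-1\Big)=o_k(1).$$
Different $i$ give different bubbles, since $\delta_{ij}\le1/k$. The matching is thus a locally constant bijection, and $m=(m_i)$ is smooth.

*Decoupling.* Let $\mathsf A$ be the invertible $(N+2)\times(N+2)$ matrix in (Z2). In $\Lambda_i(\gamma_R-W)$, the $i$-th matched pair contributes $(-1)^i\mathsf Am_i+O(|m_i|^2)$. The $n$-th pair, for $n\ne i$, contributes $O(\delta_{in}|m_n|)$. The cutoff and $\Gamma\xi$ contribute $o_R(1)$. Also $\pi(\gamma_R)=\xi+o_R(1)$.

Put $\Psi_1=(\xi,((-1)^i\mathsf Am_i)_i)$. By (18),
$$|\Psi-\Psi_1|_\infty\le o_k(1)|m|_\infty+o_R(1).$$
So every zero of the linear homotopy from $\Psi$ to $\Psi_1$ has $|\xi|+|m|_\infty=o_R(1)$. It then has $\rho=o_R(1)$ and lies away from $\partial\mathcal M$. The two degrees therefore agree. By $(*)$, $\Psi_1$ has exactly one zero, and that zero is nondegenerate. The degree is $1$. ∎

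### 4.4 The min-max argument

Fix $k$ and $R$ as above. For $q<p$, let $E_{t,q}$ be $E_t$ with $\frac1p|u|_p^p$ replaced by $\frac1q|u|_q^q$. This subcritical functional satisfies the Palais–Smale condition and has a locally Lipschitz gradient.

Young's inequality gives $E_{t,q}\ge E_t-(\frac1q-\frac1p)|\Omega|$. Also $E_{t,q}\to E_t$ uniformly on compact sets as $q\to p$. By (23) and Proposition 9, for $q$ near $p$ and $|t|\le t_0$,
$$c_q(t):=\inf_{\gamma\in\mathcal H}\max_{\mathcal M}E_{t,q}\circ\gamma\in[kc_*-2\eta_k,\ kc_*+2\eta_k]. \tag{24}$$
Consider the flow of $-\nabla E_{t,q}/(1+\|\nabla E_{t,q}\|)$, cut off so that it vanishes below the level $kc_*-c_2/2$. It keeps nearly optimal maps in $\mathcal H$, because $\eta_k=o(1/k)$. Hence $c_q(t)$ is a critical value.

Critical points at these levels are bounded in $H$ as $q\to p$, since their energy equals $(\frac12-\frac1q)|u|_q^q$.

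**Proof of Theorem C(2).** Take $t=0$, let $q\to p$, and apply Lemmas 5(b) and 6. ∎

**Proof of Theorem C(1).** The function $c_q$ is nonincreasing. We claim that if it is differentiable at $t$, then some critical point at level $c_q(t)$ satisfies
$$|u|_2^2\le-2c_q'(t). \tag{25}$$

For small $\tau>0$, choose $\gamma\in\mathcal H$ with $\max E_{t-\tau,q}\circ\gamma\le c_q(t-\tau)+\tau^2$. Any $u$ in its image with $E_{t,q}(u)\ge c_q(t)$ satisfies
$$\tfrac\tau2|u|_2^2\le c_q(t-\tau)-c_q(t)+\tau^2 .$$
Run the flow for time $\sqrt\tau$. Some trajectory starting in the image of $\gamma$ stays at levels in $[c_q(t),c_q(t)+O(\tau)]$. It has length at most $\sqrt\tau$, and it contains a point where the gradient is $O(\tau^{1/4})$. Letting $\tau\to0$ and using the Palais–Smale condition proves (25).

Choose $q_n\uparrow p$, and put $D_k(t)=\liminf_n(-2c_{q_n}'(t))$. By (24) and Fatou's lemma,
$$\int_{-t_0}^{t_0}D_k\,dt\le8\eta_k\to0 .$$
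So $\liminf_kD_k(t)=0$ for almost every $t$. Fix such a $t$, at which all the countably many functions $c_{q_n}$, for all $k$, are differentiable.

For each $k$ with $D_k(t)<\infty$, take a weak limit of the critical points in (25) along a subsequence realizing $D_k(t)$. The limit $u_k$ solves (P) with parameters $(a+t,b+t)$. By Lemma 5(a),
$$0<|u_k|_2^2\le D_k(t).$$
Thus there are nonzero solutions tending to $0$ in $L^2$. By Lemma 5(a) with $q_n=p$, their norms in $H$, and hence their energies, tend to infinity. By Lemma 6 they eventually change sign.

Countably many such intervals of $t$ cover the intersection of $\mathcal R$ with any line parallel to the diagonal. This proves Theorem C. ∎

Finally, $(\lambda,\lambda)\in\mathcal R$ whenever $\lambda>0$ is not an eigenvalue. Theorem A therefore follows from Theorems B and C(1).

## References

- [BE] G. Bianchi, H. Egnell, A note on the Sobolev inequality, *J. Funct. Anal.* 100 (1991).
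- [BN] H. Brezis, L. Nirenberg, Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents, *Comm. Pure Appl. Math.* 36 (1983).
- [CPS] G. Cerami, D. Passaseo, S. Solimini, Infinitely many positive solutions to some scalar field equations with nonsymmetric coefficients, *Comm. Pure Appl. Math.* 66 (2013).
- [CSZ] Z. Chen, N. Shioji, W. Zou, Ground state and multiple solutions for a critical exponent problem, *NoDEA* 19 (2012).
- [CW] M. Clapp, T. Weth, Multiple solutions for the Brezis–Nirenberg problem, *Adv. Differential Equations* 10 (2005).
- [DS] G. Devillanova, S. Solimini, Concentration estimates and multiple solutions to elliptic problems at critical growth, *Adv. Differential Equations* 7 (2002).
- [Eg] H. Egnell, Extremal properties of the first eigenvalue of a class of elliptic eigenvalue problems, *Ann. Scuola Norm. Sup. Pisa* 14 (1987).
- [FJ] D. Fortunato, E. Jannelli, Infinitely many solutions for some nonlinear elliptic problems in symmetrical domains, *Proc. Roy. Soc. Edinburgh A* 105 (1987).
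- [FLN] D. G. de Figueiredo, P.-L. Lions, R. D. Nussbaum, A priori estimates and existence of positive solutions of semilinear elliptic equations, *J. Math. Pures Appl.* 61 (1982).
- [Gr] M. Gromov, Isoperimetry of waists and concentration of maps, *Geom. Funct. Anal.* 13 (2003).
- [HLWW] R. He, X. Liu, J. Wei, Y. Wu, A refined blow-up analysis of the Brezis–Nirenberg equation and its application: the one-bubble case for $N\ge4$, arXiv:2607.11132.
- [IV] A. Iacopetti, G. Vaira, Sign-changing blowing-up solutions for the Brezis–Nirenberg problem in dimensions four and five, arXiv:1504.05010.
- [Li] P.-L. Lions, The concentration-compactness principle in the calculus of variations. The limit case, part 1, *Rev. Mat. Iberoamericana* 1 (1985).
- [LVWW] F. Li, G. Vaira, J. Wei, Y. Wu, On Brezis–Nirenberg problems: open questions and new results in dimension six, arXiv:2509.19863.
- [LZ] Y. Y. Li, L. Zhang, Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations, *J. Anal. Math.* 90 (2003).
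- [PS] K. Perera, C. Sportelli, New linking theorems with applications to critical growth elliptic problems with jumping nonlinearities, arXiv:2207.01347.
- [Re] O. Rey, The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent, *J. Funct. Anal.* 89 (1990).
- [St] M. Struwe, The existence of surfaces of constant mean curvature with free boundaries, *Acta Math.* 160 (1988).
- [SWY] L. Sun, J. Wei, W. Yang, On Brezis' first open problem: a complete solution, arXiv:2503.06904.
- [SZ] M. Schechter, W. Zou, On the Brézis–Nirenberg problem, *Arch. Ration. Mech. Anal.* 197 (2010).
- [WY] J. Wei, S. Yan, Infinitely many solutions for the prescribed scalar curvature problem on $S^N$, *J. Funct. Anal.* 258 (2010).
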